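\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Patt}[2]{\mathcal{L}_{#2}(#1)}
\newcommand{\orb}[1]{\overline{\mathcal{O}(#1)}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Periodicity of Low Complexity Tilings by a Dimension Count}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider colorings of $\Z^2$ that contain at most $|D|$ patterns of a finite
convex shape $D$, for example at most $nm$ patterns of size $n\times m$.
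Kari and Moutot proved that the orbit closure of such a coloring contains a
periodic coloring, and deduced that the domino problem is decidable in this
setting. We give a short, self-contained proof that uses Laurent polynomials and
one dimension count, and no topological dynamics. It shows that the coloring
itself is periodic, as Nivat conjectured for rectangles. We also give a short
proof of the theorem of Kari and Moutot on one-sided determinism, which is no
longer needed to obtain periodicity.
\end{abstract}

\section{Introduction}

Given a finite list of allowed local patterns, can the grid $\Z^2$ be colored
using these patterns only? This is the domino problem. No algorithm solves it,
and some lists admit only non-periodic colorings~\cite{berger}. Kari and
Moutot~\cite{km} showed that both phenomena disappear for short lists. Their
main theorem says that if a coloring has at most $nm$ patterns of size
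$n\times m$, then some limit of its translates is periodic, and that the
rectangle may be replaced by any convex shape. \emph{Nivat's
conjecture}~\cite{nivat} asserts that the coloring itself is periodic.

The proof in~\cite{km} starts from the annihilating polynomials of Kari and
Szabados~\cite{ks} and passes to a subshift with no direction of one-sided
determinism. It then splits into two cases. One is settled by a theorem of Boyle
and Lind~\cite{bl}, and the other by two lemmas of Szabados~\cite{szabados} on
the balanced sets of Cyr and Kra~\cite{ck}.

In this paper we keep only the annihilators, and we prove what we need about
them. The number of $D$-patterns of a coloring $c$ is the dimension of the space
of functions of these patterns. Affine functions would already give dimension
$|D|+1$, were it not for linear relations. We show that there is at most one
relation for each position of a certain polygon $Z$ inside $D$. If $c$ is not
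periodic, then the product of the colors in two suitable cells of $Z$ has no
annihilator, so each position of $Z$ also supplies one new dimension. The gain
covers the loss, and $c$ has more than $|D|$ patterns
(Theorem~\ref{thm:periodic}). Separately, we shorten the proof of the theorem
of~\cite{km} on determinism (Theorem~\ref{thm:det}). The recoding of Wang tiles
in~\cite{km} is an independent result that we do not discuss.

Several ideas come from earlier work. Lemmas~\ref{lem:rec}, \ref{lem:ks}
and~\ref{lem:gcd} are essentially in~\cite{ks}, as is the use of annihilators to
count linear relations. The idea of Section~\ref{sec:det}, to take as many
configurations with periodic differences as possible, is from~\cite{km}.

Nivat's conjecture is listed as open in~\cite{cg}, but we recall two later,
unrefereed manuscripts that announce proofs. We have not been able to consult
them, and we describe and attribute them from memory. The first~\cite{ho} treats
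rectangles. It lowers the complexity by applying a line polynomial, and reduces
by induction to the case of two periodic components treated
in~\cite{szabados}. The second~\cite{apex} treats convex shapes and is the
closest to this paper. It reduces a counterexample, by a long dynamical argument,
to a \emph{star configuration} (see~\cite{cg}), and then counts linear and
quadratic functions of its patterns. We owe to it the plan of compensating for
linear relations by the translates of a product of two cells of a polygon. Our
contribution is to require of this product just that it have no annihilator, and
to find such a product in the given coloring (Proposition~\ref{prop:product}).
This removes the reduction altogether. We claim no priority for the statement of
Theorem~\ref{thm:periodic}, and our proofs use no result of these manuscripts.

\section{Preliminaries}

A \emph{configuration} is a function $c:\Z^2\to\C$ with finitely many values. It
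is \emph{integral} if the values are integers, which can always be arranged by
renaming the colors. A vector $u\neq0$ is a \emph{period} of $c$ if
$c(z+u)=c(z)$ for all $z$. We call $c$ \emph{periodic} if it has a period, and
\emph{two-periodic} if it has two linearly independent periods. In the latter
case it has a period in every rational direction.

A \emph{shape} is a finite set $D\subseteq\Z^2$. It is \emph{convex} if
$D=\conv(D)\cap\Z^2$. The \emph{$D$-pattern} of $c$ at $z$ is the tuple
$(c(z+u))_{u\in D}$, and $\Patt{c}{D}$ is the set of these patterns. We say that
$c$ has \emph{low complexity} with respect to $D$ if $|\Patt{c}{D}|\leq|D|$.

\subsection{Algebraic concepts}

Let $R=\C[x^{\pm1},y^{\pm1}]$, a unique factorization domain whose elements we
call polynomials, and write $X^{(i,j)}=x^iy^j$. The \emph{support} $\supp f$ of
$f=\sum f_uX^u$ is the set of $u$ with $f_u\neq0$, and the \emph{Newton polygon}
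of $f$ is $N(f)=\conv(\supp f)$. Recall that $N(fg)=N(f)+N(g)$ for non-zero $f$
and $g$.

The ring $R$ acts on configurations by $(X^uc)(z)=c(z+u)$, and one-variable
polynomials act on sequences in the same way. We write $\odot$ for the pointwise
product, so that $X^u(a\odot b)=X^ua\odot X^ub$. The \emph{annihilators} of $c$
form the ideal $\Ann(c)=\{f\in R\mid fc=0\}$. Let
\[
\T=\{c \mid \Ann(c)\neq\{0\}\}.
\]
This set contains all periodic configurations. As $R$ is a domain, $\T$ is closed
under sums and under the action of $R$, and
\begin{equation}\label{eq:sat}
g\neq0 \text{ and } g\psi\in\T\quad\Longrightarrow\quad\psi\in\T .
\end{equation}

\begin{lemma}\label{lem:rec}
Let $A\subseteq\C$ be finite and let $g\neq0$ be a polynomial in one variable.
The sequences in $A^\Z$ annihilated by $g$ have a common period $n\geq1$. Hence a
configuration annihilated by a non-zero polynomial in $X^v$, where $v\neq0$, has
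a period $nv$.
\end{lemma}

\begin{proof}
The recurrence given by $g$ can be run in both directions, so a fixed number of
consecutive terms determines a solution. Thus $A^\Z$ contains finitely many
solutions. The shift permutes them, and we let $n$ be the order of this
permutation. For the last claim, restrict the configuration to each set $z+\Z v$.
\end{proof}

\begin{lemma}[Kari and Szabados~\cite{ks}]\label{lem:ks}
An integral configuration $c$ of low complexity with respect to a shape $D$ is
annihilated by a product of polynomials $X^u-1$ with $u\neq0$.
\end{lemma}

\begin{proof}
The at most $|D|$ patterns lie on an affine hyperplane of $\Q^D$, so $hc$ is
constant for some $h\neq0$ with integer coefficients. Then
$f=(x-1)h=\sum f_uX^u$ annihilates $c$. Put $f^{(n)}=\sum f_uX^{nu}$ and
$M=\max|c|\cdot\sum|f_u|$.

Suppose that $f^{(n)}c=0$ and that $p>M$ is prime. Since
$f^{(np)}\equiv(f^{(n)})^p \pmod p$, the values of $f^{(np)}c$ are multiples of
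$p$. Their absolute values are at most $M$, so $f^{(np)}c=0$. Let $r=M!$. For
$k\geq0$ all prime factors of $1+kr$ exceed $M$, so $f^{(1+kr)}c=0$. It follows
that for every $Q(t)=\sum_kQ_kt^k\in R[t]$,
\[
\sum_u f_uX^u\,Q(X^{ru})=\sum_kQ_k\,f^{(1+kr)}\in\Ann(c).
\]
Fix $v\in\supp f$ and take $Q(t)=\prod(t-X^{ru})$, the product being over
$u\in\supp f\setminus\{v\}$. Only the term $u=v$ survives on the left, and it is
a unit times $\prod(X^{r(v-u)}-1)$.
\end{proof}

\subsection{Dynamical systems concepts}

The following notions play no role in Section~\ref{sec:periodic}. For a finite
set $A$, a \emph{subshift} is a closed, translation invariant subset of the
compact space $A^{\Z^2}$. The \emph{orbit closure} $\orb{c}$ is the smallest
subshift containing $c$. An annihilator of $c$ annihilates all its elements.
By compactness, every non-empty subshift contains a \emph{minimal} non-empty
one, and a minimal subshift is the orbit closure of each of its elements.

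For $u\in\Z^2\setminus\{0\}$ let $H_u=\{z\in\Z^2\mid\langle z,u\rangle<0\}$. A
subshift is \emph{deterministic} in direction $u$ if any two of its elements that
agree on $H_u$ are equal. If this holds for $u$ but fails for $-u$, then $u$ is a
direction of \emph{one-sided determinism}.

For $P\subseteq A^D$, let $\mathcal{V}(P)$ be the subshift of all
$c\in A^{\Z^2}$ with $\Patt{c}{D}\subseteq P$.

\section{Our results}

We prove two theorems, in Sections~\ref{sec:det} and~\ref{sec:periodic}
respectively. Neither proof uses the other.

\begin{theorem}[Kari and Moutot~\cite{km}]\label{thm:det}
If a configuration $c$ has a non-zero annihilator, then there is $c'\in\orb{c}$
such that $\orb{c'}$ has no direction of one-sided determinism.
\end{theorem}

\begin{theorem}\label{thm:periodic}
A configuration that has low complexity with respect to a convex shape is
periodic.
\end{theorem}

Since $c\in\orb{c}$, the periodicity theorem of~\cite{km} is an immediate
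consequence, and so is its corollary for uniformly recurrent configurations.

\begin{corollary}[\cite{km}]
If $c$ has low complexity with respect to a rectangle, or to any convex shape,
then $\orb{c}$ contains a periodic configuration.\qed
\end{corollary}

\begin{corollary}[\cite{km}]
Let $D$ be a convex shape and let $P\subseteq A^D$ satisfy $|P|\leq|D|$. If
$\mathcal{V}(P)$ is non-empty, it contains a two-periodic configuration. Given
such $D$ and $P$, one can decide whether $\mathcal{V}(P)$ is empty.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:periodic}, any element of $\mathcal{V}(P)$ has a period $u$.
The elements with period $u$ can be read as a non-empty one-dimensional subshift
of finite type. This has a periodic point, which is a two-periodic configuration.
For the decision procedure, follow Wang~\cite{wang}: search in parallel for a
two-periodic element of $\mathcal{V}(P)$ and for a finite square with no valid
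coloring. By compactness and the first claim, exactly one search succeeds.
\end{proof}

\section{Ruling out one-sided determinism}
\label{sec:det}

Here we prove Theorem~\ref{thm:det}. Let $Y\subseteq A^{\Z^2}$ be a minimal
subshift inside $\orb{c}$, and let $f\neq0$ annihilate $c$. Suppose that $Y$ is
deterministic in direction $u$. It suffices to show that $Y$ is deterministic in
direction $-u$, for then any $c'\in Y$ will do. After a change of basis of
$\Z^2$, the half planes $H_u$ and $H_{-u}$ consist of the rows $j>0$ and $j<0$,
respectively.

\begin{lemma}\label{lem:diff}
There is $n\geq1$ such that $e-e'$ has period $(n,0)$ whenever $e,e'\in Y$ agree
on all rows $j<0$.
\end{lemma}

\begin{proof}
We may assume that $f=\sum_{j\leq0}f_j(x)y^j$ with $f_0\neq0$. Take $n$ from
Lemma~\ref{lem:rec} for $f_0$ and the set $(A-A)-(A-A)$. Let $d=e-e'$ and
$d'=(x^n-1)d$. If $d'\neq0$, it has a lowest non-zero row $j$. As $fd'=0$, this
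row is annihilated by $f_0$, so it has period $n$. For every $i$, the sequence
$k\mapsto d(i+kn,j)$ is then an arithmetic progression with difference $d'(i,j)$.
It is bounded, so $d'(i,j)=0$, contrary to the choice of $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Call two elements of $Y$ \emph{equivalent} if their difference has period
$(n,0)$. By determinism and compactness, there is $k\geq1$ such that any $k$
consecutive rows of an element of $Y$ determine the row just below them. Let
$\nu(e)$ be the number of different restrictions to the rows $1,\dots,k$ among
the configurations equivalent to $e$. Equivalent configurations agree on these
rows as soon as they agree on the box $\{1,\dots,n\}\times\{1,\dots,k\}$. Hence
$\nu$ is bounded and, by compactness, the set $K\subseteq Y$ on which $\nu$ is
maximal is closed.

Clearly $\nu(xe)=\nu(e)$. Also $\nu(ye)\geq\nu(e)$, because the rows
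$2,\dots,k+1$ determine the rows $1,\dots,k$. So $xK=K$ and $yK\subseteq K$, and
$\bigcap_{j\geq0}y^jK$ is a non-empty subshift. By minimality it equals $Y$, so
$\nu$ is constant.

Within each equivalence class, the surjection from the contents of the rows
$2,\dots,k+1$ to the contents of the rows $1,\dots,k$ is therefore a bijection.
Thus equivalent configurations that agree on $k$ consecutive rows also agree on
the row just above. By Lemma~\ref{lem:diff} and induction, two elements of $Y$
that agree on all rows $j<0$ are equal.
\end{proof}

\section{Periodicity of low complexity configurations}
\label{sec:periodic}

Here we prove Theorem~\ref{thm:periodic}. Let $c$ be an integral configuration of
low complexity with respect to a convex shape $D$, and assume that $c$ is not
periodic.

Let $F$ be a greatest common divisor of the elements of $\Ann(c)$. By
Lemma~\ref{lem:ks}, $F$ divides a product of polynomials
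$X^{kv}-1=\prod_{\zeta^k=1}(X^v-\zeta)$ with $v$ primitive. Each $X^v-\zeta$ is
irreducible, since it becomes $x-\zeta$ in a suitable basis of $\Z^2$. So we may
take $F$ to be a product of such binomials. We set $Z=N(F)$.

\begin{lemma}\label{lem:gcd}
For $f\in R$, the configuration $fc$ is two-periodic if and only if $F$ divides
$f$. Moreover, $F$ has factors $X^v-\zeta$ and $X^w-\xi$ with $v$ and $w$
linearly independent and $\zeta\xi\neq0$.
\end{lemma}

\begin{proof}
If $fc$ has periods $(n,0)$ and $(0,n)$, then $F$ divides both $(x^n-1)f$ and
$(y^n-1)f$, and hence divides $f$. For the converse, note that the elements of
$\Ann(Fc)=\Ann(c)/F$ have greatest common divisor $1$. By Gauss's lemma they
generate the unit ideal of the principal ideal domain $\C(x)[y^{\pm1}]$. Clearing
denominators, we find a non-zero polynomial in $x$ alone in $\Ann(Fc)$, and
symmetrically one in $y$ alone. By Lemma~\ref{lem:rec}, $Fc$ is two-periodic, and
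so is $fc$ for every multiple $f$ of $F$.

If the last claim failed, $F$ would be a polynomial in a single $X^v$. Choosing a
period $nv$ of $Fc$, we would have $(X^{nv}-1)Fc=0$, and $c$ would be periodic by
Lemma~\ref{lem:rec}.
\end{proof}

The next two lemmas do not involve $c$. The first produces configurations outside
$\T$, and the second is a standard fact of plane geometry.

\begin{lemma}\label{lem:cross}
Let $a$ have period $p$ and let $b$ have period $q$, where $p$ and $q$ are
linearly independent. If neither $a$ nor $b$ is two-periodic, then
$X^sa\odot X^tb\notin\T$ for some $s,t\in\Z^2$.
\end{lemma}

\begin{proof}
Let $m$ be the index of $\Lambda=\Z p+\Z q$ in $\Z^2$. Up to shifts there are at
most $m$ sequences $\alpha_j=a(s+jq)$, one for each class of $s$ modulo
$\Lambda$. If all were periodic, $a$ would have a period parallel to $q$. So we
can choose $s$ such that $\alpha$ is not periodic, and likewise $t$ such that
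$\beta_i=b(t+ip)$ is not periodic. The product $\psi=X^sa\odot X^tb$ satisfies
\[
\psi(ip+jq)=\beta_i\alpha_j .
\]
By Lemma~\ref{lem:rec} the shifts of $\alpha$ are linearly independent, and so
are those of $\beta$. Hence the functions $(i,j)\mapsto\beta_{i+k}\alpha_{j+l}$,
for $k,l\in\Z$, are linearly independent. Thus no non-zero polynomial with
support in $\Lambda$ annihilates $\psi$. But every $g\neq0$ has a non-zero
multiple with support in $m\Z^2\subseteq\Lambda$, namely
$\prod_{\omega^m=\eta^m=1}g(\omega x,\eta y)$. So $\psi\notin\T$.
\end{proof}

\begin{lemma}\label{lem:chord}
Let $C$ be a convex polygon with vertices in $\Z^2$. If $r\in\Z^2$ is a
difference of two points of $C$, then it is a difference of two points of
$C\cap\Z^2$.
\end{lemma}

\begin{proof}
Assume $r\neq0$, and move a line parallel to $r$ across $C$. The length of the
chord that it cuts varies affinely between consecutive passages through vertices.
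So some longest chord has a vertex $z$ as an endpoint. Its length is at least
that of $r$, so $z+r$ or $z-r$ lies in $C$.
\end{proof}

\begin{proposition}\label{prop:product}
There are $s,t\in Z\cap\Z^2$ such that $X^sc\odot X^tc\notin\T$.
\end{proposition}

\begin{proof}
Using Lemma~\ref{lem:gcd}, write $F=(X^v-\zeta)G=(X^w-\xi)G'$, and put $a=Gc$ and
$b=G'c$. By the same lemma $a$ and $b$ are not two-periodic, whereas
\[
(X^v-\zeta)a=(X^w-\xi)b=Fc
\]
is two-periodic. For a suitable $n\geq1$ the polynomial $(X^{nv}-1)(X^v-\zeta)$
therefore annihilates $a$, so $a$ has a period parallel to $v$ by
Lemma~\ref{lem:rec}. Likewise $b$ has a period parallel to $w$. By
Lemma~\ref{lem:cross}, some product $\psi_{s,t}=X^sa\odot X^tb$ lies outside
$\T$.

Translating $s$ and $t$ together translates $\psi_{s,t}$. Moreover,
\[
\psi_{s+v,t}-\zeta\psi_{s,t}=X^sFc\odot X^tb
\qquad\text{and}\qquad
\psi_{s,t+w}-\xi\psi_{s,t}=X^sa\odot X^tFc
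\]
are periodic, being products of a periodic and a two-periodic configuration. So
whether $\psi_{s,t}\in\T$ depends only on the class of $s-t$ modulo $\Z v+\Z w$.
Hence $X^qa\odot b\notin\T$ for some $q=\lambda v-\mu w\in\Z^2$ with
$0\leq\lambda,\mu<1$.

Expanding $a=Gc$ and $b=G'c$, we find $s'\in\supp G$ and $t'\in\supp G'$ with
$X^{q+s'}c\odot X^{t'}c\notin\T$. Since $Z=N(G)+[0,v]=N(G')+[0,w]$, the lattice
vector
\[
q+s'-t'=(s'+\lambda v)-(t'+\mu w)
\]
is a difference of two points of $Z$. By Lemma~\ref{lem:chord} it equals $s-t$
with $s,t\in Z\cap\Z^2$. Then $X^sc\odot X^tc$ is a translate of
$X^{q+s'}c\odot X^{t'}c$, and so lies outside $\T$.
\end{proof}

It remains to count.

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Let $V$ be the vector space of configurations whose value at $z$ is a function of
the $D$-pattern of $c$ at $z$. Then $\dim V=|\Patt{c}{D}|$. Let
\[
E=\{u\in\Z^2\mid u+Z\subseteq\conv(D)\}.
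\]

Let $L\subseteq V\cap\T$ be the span of the constant $1$ and the $|D|$ translates
$X^uc$ with $u\in D$. A linear relation among these generators is given by a
polynomial $f$ with support in $D$ such that $fc$ is constant. By
Lemma~\ref{lem:gcd} we have $f=hF$. If $f\neq0$, then
$N(h)+Z=N(f)\subseteq\conv(D)$, so $\supp h\subseteq E$. The relations thus form
a space of dimension at most $|E|$, and
\[
\dim L\geq|D|+1-|E| .
\]

Let $\psi=X^sc\odot X^tc$ be given by Proposition~\ref{prop:product}. For
$u\in E$, the cells $u+s$ and $u+t$ lie in $\conv(D)\cap\Z^2=D$, so
$X^u\psi\in V$. By~\eqref{eq:sat}, no non-trivial linear combination of these
$|E|$ translates lies in $\T$. In particular they are linearly independent modulo
$L$. Therefore
\[
|\Patt{c}{D}|=\dim V\geq\dim L+|E|\geq|D|+1 ,
\]
which contradicts the low complexity of $c$.
\end{proof}

\section{Conclusions}

The mechanism is visible in the sum $c$ of the indicator functions of the two
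axes. Here $F=(x-1)(y-1)$, and for an $n\times m$ rectangle the space $L$ has
dimension only $n+m$. But $c\odot c-c$ is supported on the origin alone, so
$c\odot c$ has no annihilator. Its translates supply the missing $(n-1)(m-1)$
dimensions.

Convexity of $D$ enters at one point, to ensure that $u+s$ and $u+t$ belong to
$D$. It cannot be dropped, since Theorem~\ref{thm:periodic} fails for general
shapes~\cite{cassaigne}. The count does not address the conjecture of Kari and
Moutot~\cite{km} that, for an arbitrary shape $D$, a non-empty $\mathcal{V}(P)$
with $|P|\leq|D|$ contains a periodic configuration.

\begin{thebibliography}{99}

\bibitem{apex} Apex Intelligence. \emph{The convex Nivat conjecture}. Unrefereed
manuscript, 2026. Cited from memory; details not verified.

\bibitem{berger} R.~Berger. The undecidability of the domino problem.
\emph{Mem. Amer. Math. Soc.} 66, 1966.

\bibitem{bl} M.~Boyle and D.~Lind. Expansive subdynamics.
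\emph{Trans. Amer. Math. Soc.} 349:55--102, 1997.

\bibitem{cassaigne} J.~Cassaigne. Subword complexity and periodicity in two or
more dimensions. In \emph{Developments in Language Theory}, 1999.

\bibitem{cg} C.~F.~Colle and E.~Garibaldi. A modular structure theorem for
minimal periodic decompositions and periodicity of configurations with
$P_\eta(4,n)\leq4n$. arXiv:2606.10193, 2026.

\bibitem{ck} V.~Cyr and B.~Kra. Nonexpansive $\Z^2$-subdynamics and Nivat's
conjecture. \emph{Trans. Amer. Math. Soc.} 367:6487--6537, 2015.

\bibitem{ho} B.~S.~Ho. Machine-generated proof of Nivat's conjecture, posted
online, 2026. Cited from memory; details not verified.

\bibitem{km} J.~Kari and E.~Moutot. Decidability and periodicity of low
complexity tilings. arXiv:1904.01267. Conference version in \emph{STACS 2020}.

\bibitem{ks} J.~Kari and M.~Szabados. An algebraic geometric approach to Nivat's
conjecture. \emph{Inform. and Comput.} 271, 2020. arXiv:1605.05929.

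\bibitem{nivat} M.~Nivat. Invited talk at ICALP, Bologna, 1997.

\bibitem{szabados} M.~Szabados. Nivat's conjecture holds for sums of two periodic
configurations. In \emph{SOFSEM 2018}. arXiv:1710.05360.

\bibitem{wang} H.~Wang. Proving theorems by pattern recognition II.
\emph{Bell System Tech. J.} 40:1--41, 1961.

\end{thebibliography}

\end{document}
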